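\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Maximal averages and Fourier decay]{Maximal averages over degenerate hypersurfaces:\\ a dimension-free range from Fourier decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Stein and Iosevich--Sawyer conjectured that if a smooth density on a hypersurface in $\R^d$ has Fourier decay of order $\rho\le 1/2$, then the maximal operator over its dilates is bounded on $L^p$ for $p>1/\rho$. We prove boundedness for $p>1/\rho+\rho$ in every dimension, with no further assumption on the hypersurface. The term $\rho$ is not removed. The proof rests on a weighted form of the radial principle of decoupling, and on a theorem saying that a piece of a hypersurface must be very thin if hyperplanes touch it to high order at typical points.
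\end{abstract}

\maketitle

\section{Introduction}

The theory of maximal averages over surfaces began with the spherical maximal theorem of Stein \cite{Ste76} and the circular maximal theorem of Bourgain \cite{Bou86}. Let $S\subseteq\R^d$ be a smooth submanifold, and let $\mu$ be a \emph{smooth density} on $S$, that is, surface measure multiplied by a nonnegative smooth function of compact support. Put
\[
\M f(x):=\sup_{t>0}\Big|\int f(x-ty)\,d\mu(y)\Big|.
\]
A basic problem is to deduce $L^p$ bounds for $\M$ from the decay estimate
\begin{equation}\label{eq:decay}
|\widehat\mu(\xi)|\lesssim|\xi|^{-\rho}.
\end{equation}
When $\rho>1/2$, an $L^2$ argument gives boundedness for $p>1+1/(2\rho)$ \cite{Gre81,RdF86}. That argument gives nothing when $\rho\le1/2$. Stein (for $\rho=1/2$) and Iosevich and Sawyer \cite{IS97} proposed the following; see also \cite{IKM10,Oh25}.

\begin{conj}\label{conj}
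Let $S$ be a hypersurface, and suppose \eqref{eq:decay} holds with $0<\rho\le1/2$. Then $\M$ is bounded on $L^p(\R^d)$ for $p>1/\rho$.
\end{conj}

Table \ref{tab} lists the main earlier results. The sharp ones restrict the dimension, the shape of $S$ or the value of $\rho$.

\begin{table}[h!]
\centering
\begin{tabular}{|l|l|l|l|}
\hline Results & $d$ & assumptions & range\\
\hline Iosevich \cite{Ios94} & $2$ & finite type & sharp\\
\hline Ikromov--Kempe--M\"uller \cite{IKM10} & $3$ & transversality & sharp\\
\hline Sogge \cite{Sog95} & any & one nonzero principal curvature & $p>2$\\
\hline Iosevich--Sawyer \cite{IS97} & any & convex, finite line type & sharp\\
\hline Oh \cite{Oh25} & any & finite type, $\rho=1/2$ & $p>2$\\
\hline Sogge--Stein \cite{SS85} & any & Gaussian curvature not flat & $p$ large\\
\hline Oh \cite{Oh25} & any & finite type & $p$ large\\
\hline
\end{tabular}
\caption{Maximal estimates for hypersurfaces in $\R^d$ with $p>2$.}\label{tab}
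\end{table}

The work closest to ours is that of Oh \cite{Oh25}. For $\rho<1/2$, the exponent obtained there grows with the order of contact between $S$ and its tangent planes. Under \eqref{eq:decay} this order can be as large as $(d-1)/\rho$. We show that the dimension plays no role, and that the conjectured exponent is correct up to an additive error of at most $\rho$.

\begin{thm}\label{thm:main}
Let $\mu$ be a smooth density on a smooth hypersurface in $\R^d$, $d\ge2$, and suppose \eqref{eq:decay} holds with $0<\rho\le1/2$. Then $\M$ is bounded on $L^p(\R^d)$ for
\[
p>\frac1\rho+\rho .
\]
\end{thm}

No convexity, analyticity, finite type or transversality is assumed. We stress that Conjecture \ref{conj} itself is not proved here. At $\rho=1/2$ the theorem of Oh is stronger, and ours becomes more accurate as $\rho$ decreases.

\subsection{The slab condition}
We use \eqref{eq:decay} only through the following consequence (Lemma \ref{lem:slab}):
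\begin{equation}\label{eq:slab}
\mu(\{y:|\xi\cdot y-b|\le\delta\})\lesssim\delta^\rho\qquad\text{for all }|\xi|=1,\ b\in\R,\ \delta>0.
\end{equation}
The argument works in any codimension $c\ge1$. Define
\begin{equation}\label{eq:pstar}
p_*=p_*(\rho,c):=\frac1\rho+\max_{D\in\Z,\ D\ge c+1}\ \frac{D-1/\rho}{1+\binom{D-c}{2}} .
\end{equation}
Note that $p_*\ge\max\{1/\rho,c+1\}$.

\begin{thm}\label{thm:general}
Let $\mu$ be a smooth density on a smooth submanifold of codimension $c$ in $\R^d$, and suppose \eqref{eq:slab} holds for some $\rho>0$. Then $\M$ is bounded on $L^p(\R^d)$ for $p>p_*(\rho,c)$.
\end{thm}

If $x:=1/\rho-c+1\ge2$, then $p_*\le1/\rho+1/x$. Indeed, with $l=D-c+1$ this amounts to $x(l-x)\le1+\binom{l-1}2$. That is immediate for $l=2,3$, and follows from $x(l-x)\le l^2/4$ for $l\ge4$. Taking $c=1$ gives Theorem \ref{thm:main}. The exact value is a little better: $p_*(1/3,1)=3+2/7$ and $p_*(1/10,1)<10.06$.

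We next describe the two ingredients informally.

\subsection{A weighted radial principle}
Pramanik and Seeger \cite{PS07} applied Wolff's decoupling inequality \cite{Wol00} to maximal averages over curves, by an iteration which approximates a cone by simpler surfaces at intermediate scales. Li and Yang \cite{LY24} turned this iteration into a general \emph{radial principle}: one freezes the radial variable at a negligible cost, and then decouples the base of the cone in boundedly many steps. For cones over moment curves, see \cite{BGHS21,KLO23}.

Let $\Gamma$ parametrise $S$. We let the entire Taylor polynomial of the phase $\xi\cdot\Gamma$ take the place of the radial variable. Freezing has a useful side effect. A frozen piece $g$ of the average has a positive majorant $U$ which is essentially constant on every region where a decoupling step takes place. The iteration can therefore carry $U$ along, and it bounds
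\[
\int|g|^{2p-2}\,U^{2-p}.
\]
Since $U$ is an average of the same kind as the original one, it can then be absorbed into the left-hand side of the maximal inequality. The outcome is that a piece of $S$ whose $r$-balls all have thickness at least $hr^m$ has maximal norm about $h^{-1/p}$, for $p>m$.

The weighted inequality is a relative of refined decoupling \cite{GIOW20,CLPY}. Gan, Oh and Shin \cite{GOS26} combined refined decoupling with an estimate for positive sums of plates to prove the helical maximal theorem in all dimensions. Their argument is an induction on the exponent, while ours is an absorption at a fixed exponent.

\subsection{Thinness}
Condition \eqref{eq:slab} says that a piece of $S$ of mass $w$ has thickness at least $w^{1/\rho}$. Parametrise such a piece by the unit cube. Suppose that on a typical $r$-ball of the cube, the thickness is smaller by a factor $r^D$. If $D>p$, the estimate above loses $r^{p-D}$. We prove that for a hypersurface this forces
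\[
w\lesssim r^{\binom{D-1}2}.
\]
The loss is linear in $D$ and the gain is quadratic, so a small increase of $p$ pays for the loss. This is the origin of \eqref{eq:pstar}.

The points that are not typical are treated in the spirit of the degeneracy locating principle of \cite{LY24}. We confine them to a sublevel set, reparametrise that set, and start again. As the operator is positive, no decoupling of the sublevel set is needed, and curved charts are allowed. The charts come from the Yomdin--Gromov lemma, which Katz and Rogers \cite{KR18} used in the Kakeya problem.

\subsection{Corollaries}
Under the transversality assumption of \cite{IKM10}, we locate the critical exponent from both sides.

\begin{cor}\label{cor:two}
Let $S$ be a hypersurface, and suppose no affine tangent plane at a point of $\supp\mu$ contains the origin. Let $\rho_0$ be the supremum of the exponents in \eqref{eq:slab}, and assume $0<\rho_0\le1/2$. Then the infimum $p_c$ of the exponents for which $\M$ is bounded satisfies $1/\rho_0\le p_c\le1/\rho_0+\rho_0$.
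\end{cor}

\begin{proof}
The upper bound follows from Theorem \ref{thm:general}. The lower bound is the usual Knapp example. By transversality there is $b_0>0$ such that the slab in \eqref{eq:slab} has mass $O(\delta)$ when $|b|\le b_0$. Let $b_0\le|b|\lesssim1$, and let $f$ be the indicator function of $\{|\xi\cdot y|\le2\delta\}$ in a large ball. Choosing $t=\xi\cdot x/b\in[1,2]$, we see that $\M f$ is at least the mass of the slab on a set of measure $\gtrsim1$. So boundedness on $L^p$ implies \eqref{eq:slab} with $\rho=1/p$.
\end{proof}

\begin{cor}\label{cor:type}
Let $S$ have any codimension and let $m\ge2$. Suppose that in local parametrisations $\sum_{1\le|\alpha|\le m}|\xi\cdot\partial^\alpha\Gamma|\gtrsim|\xi|$ on $\supp\mu$. Then $\M$ is bounded on $L^p$ for $p>m$.
\end{cor}

This is a by-product of the first ingredient; see the end of Section \ref{sec:proof}. For nondegenerate curves it is known, by \cite{Bou86} for $d=2$, \cite{KLO22,BGHS25} for $d=3$, \cite{GMO25} for $d=4$ and \cite{GOS26} in general.

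\subsection{Outline of the paper}
Section \ref{sec:radial} contains the weighted radial principle and the resulting maximal estimate. Section \ref{sec:thin} contains the thinness theorem. In Section \ref{sec:proof} we decompose $\mu$ and prove Theorem \ref{thm:general}. Standard facts are collected in Section \ref{sec:app}. The only deep results we quote are decoupling for the moment curve and the Yomdin--Gromov lemma.

\subsection{Notation}
\begin{enumerate}
\item We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, and $A\sim B$ if $A\lesssim B\lesssim A$. Implicit constants never depend on the frequency $\lambda$, which we may always take to be large.
\item The \emph{spectrum} of a function is the support of its Fourier transform.
\item $\osc_EF:=\sup_EF-\inf_EF$.
\item $k=d-c$ is the dimension of $S$.
\item $\mathcal P$ is the space of real polynomials on $\R^k$ of degree at most $N$ without constant term, with the Euclidean norm $|\cdot|$ of the coefficients, and $\nu:=\dim\mathcal P$. If $J\in\mathcal P$ has homogeneous parts $J_1,\dots,J_N$, we put
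\[
|J|_r:=\Big(\sum_{j}r^{2j}|J_j|^2\Big)^{1/2}.
\]
\item For a polynomial map $\Gamma:\R^k\to\R^d$ of degree at most $N$, the \emph{jet} $J_{u,\xi}\in\mathcal P$ is
\[
J_{u,\xi}(v):=\xi\cdot(\Gamma(u+v)-\Gamma(u)).
\]
It is linear in $\xi$. By equivalence of norms,
\begin{equation}\label{eq:jetosc}
|J_{u,\xi}|_r\sim\osc_{B(u,r)}\xi\cdot\Gamma\sim|J_{u',\xi}|_r\qquad\text{if }|u-u'|\lesssim r .
\end{equation}
\end{enumerate}

\section{The weighted radial principle}\label{sec:radial}

\subsection{Setup}
Let $\Gamma:\R^k\to\R^d$ be a polynomial map of degree at most $N$ with coefficients $O(1)$. Let $\chi\ge0$ be smooth and supported in $B(0,2)$, and put
\[
M_\Gamma f(x):=\sup_{1\le t\le2}\Big|\int f(x-t\Gamma(u))\chi(u)\,du\Big|.
\]

\begin{defn}
Let $m\ge2$ and $0<h\le1\le\lambda$. We say that $\Gamma$ is \emph{$(m,h,\lambda)$-thick} if
\[
\osc_{B(u,r)}\xi\cdot\Gamma\ge hr^m|\xi|\qquad\text{for all }u\in B(0,2),\ \lambda^{-1}\le r\le1,\ \xi\in\R^d.
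\]
\end{defn}

Let $\gamma_j(v)=(v,v^2,\dots,v^j)$. For integers $0\le a<K$, let $\Omega_a\subseteq\R^j$ be the $O(K^{-j})$-neighbourhood of $\gamma_j([a/K,(a+1)/K])$. We use the theorem of Bourgain, Demeter and Guth \cite{BDG16} in the following standard form. The case $q=j(j+1)$ is also proved in \cite{GLYZ21}, and the other cases follow by interpolation with $q=2$ and $q=\infty$.

\begin{thm}[\cite{BDG16}]\label{thm:BDG}
Let $2\le q<\infty$ and $\eps>0$. If $F_a$ has spectrum in $\Omega_a$ for each $a$, then
\[
\Big\|\sum_aF_a\Big\|_q^q\lesssim K^{\eps+\frac12(q-j(j+1))_+}\Big(\sum_a\|F_a\|_q^2\Big)^{q/2}.
\]
\end{thm}

\subsection{Statement of theorem}

\begin{thm}\label{thm:thick}
Let $2\le m<p<\infty$ and $\eps>0$, and let $\Gamma$ be $(m,h,\lambda)$-thick. If $f$ has spectrum in $B(0,\lambda)$, then
\begin{equation}\label{eq:thick1}
\|M_\Gamma f\|_p\lesssim\lambda^\eps h^{-1/p}\|f\|_p .
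\end{equation}
If in addition $h\lambda\ge1$ and $\widehat f=0$ on $B(0,\lambda/4)$, then
\begin{equation}\label{eq:thick2}
\|M_\Gamma f\|_p\lesssim\lambda^\eps h^{-1/p}(h\lambda)^{-\beta_0}\|f\|_p ,
\end{equation}
where $\beta_0>0$ depends only on $m$ and $p$. The implicit constants depend on $k,d,N,m,p,\eps$ and on the bounds for $\Gamma$ and for the derivatives of $\chi$.
\end{thm}

\subsection{Proof of Theorem \ref{thm:thick}}
Throughout the proof,
\[
q:=2p-2,\qquad\beta:=\frac{\min\{p-m,1\}}m,\qquad\E(G,U):=\int|G|^qU^{2-p}.
\]
We always have $|G|\lesssim U$, and the integrand is taken to be $0$ where $U=0$. By Lemma \ref{lem:band}(1) we may assume $h\lambda\ge1$.

\subsubsection{One weighted step}

\begin{lem}\label{lem:step}
Let $\Pi:\R^{d+1}\to\R^j$ be linear. For $0\le a<K$, let $G_a$ be a bounded function whose spectrum is compact and is mapped into $\Omega_a$ by $\Pi$. Suppose that $|G_a|\lesssim U_a$ and
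\begin{equation}\label{eq:temperate}
U_a(z+\Pi^Ty)\lesssim(1+K^{-j}|y|)^{\nu+1}U_a(z)\qquad(z\in\R^{d+1},\ y\in\R^j).
\end{equation}
Then
\[
\E\Big(\sum_aG_a,\sum_aU_a\Big)\lesssim K^{\eps+(p-1-j(j+1)/2)_+}\sum_a\E(G_a,U_a).
\]
\end{lem}

\begin{proof}
Write $G,U$ for the two sums and $\Delta$ for the power of $K$. Let $\phi$ be a Schwartz function on $\R^j$ with spectrum in the unit ball and $|\phi|\ge1$ on the unit ball. Fix $z$, and put
\[
X_a:=\int|G_a(z+\Pi^Ty)\phi(K^{-j}y)|^q\,dy .
\]
The function inside the absolute value has spectrum in a set of the form $\Omega_a$. Since $q/2-1=p-2$, Theorem \ref{thm:BDG} and H\"older's inequality give
\[
\int_{|y|\le K^j}|G(z+\Pi^Ty)|^q\,dy\lesssim\Delta\Big(\sum_aX_a^{2/q}\Big)^{q/2}\le\Delta\,U(z)^{p-2}\sum_aX_a\,U_a(z)^{2-p}.
\]
Terms with $U_a(z)=0$ are omitted, as $X_a=0$ for them by \eqref{eq:temperate}. Divide by $U(z)^{p-2}$. By \eqref{eq:temperate} we have $U(z)\lesssim U(z+\Pi^Ty)$ for $|y|\le K^j$, and
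\[
U_a(z)^{2-p}\lesssim(1+K^{-j}|y|)^{(\nu+1)(p-2)}U_a(z+\Pi^Ty)^{2-p}.
\]
Thus all weights may be moved inside the $y$-integrals, the polynomial factor being absorbed by $\phi$. Integrating in $z$ finishes the proof.
\end{proof}

\subsubsection{Thickened averages}
Let $n$ be a large integer, to be chosen at the end, and put
\[
K:=\lceil\lambda^{1/n}\rceil,\qquad\sigma:=K^{-N},\qquad r_i:=K^{-i}\quad(0\le i\le n).
\]
Implicit constants may depend on $n$, but in factors $K^C$ the exponent $C$ does not. Since $r_n\sim\lambda^{-1}$, thickness and \eqref{eq:jetosc} give
\begin{equation}\label{eq:lower}
hr_i^m|\xi|\lesssim|J_{u,\xi}|_{r_i}\lesssim r_i|\xi|\qquad(u\in B(0,2),\ 0\le i\le n).
\end{equation}

For $\theta\in[0,\infty)^{n+1}$, let $Q_\theta(J):=\sum_i\theta_i|J|_{r_i}^2$. Let $H_u^\theta$ be the Fourier multiplier operator with symbol $\exp(-Q_\theta(J_{u,\xi}))$. It is convolution with a Gaussian probability measure, and $H_u^\theta H_u^{\theta'}=H_u^{\theta+\theta'}$. Define
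\[
M^\theta f(x):=\sup_{1\le t\le2}\Big|\int(H_u^\theta f)(x-t\Gamma(u))\chi(u)\,du\Big|,
\]
so that $M^0=M_\Gamma$. Let $\mathfrak M$ be the least constant such that $\|M^\theta f\|_p\le\mathfrak M\|f\|_p$ for \emph{all} $\theta$ and all $f$ with spectrum in $B(0,\lambda)$. It is finite by Lemma \ref{lem:band}(1).

Until the last step of the proof, fix $\theta$, a number $\Lambda\in[h^{-1},\lambda]$, and a function $f$ with spectrum in $\{\Lambda/2\le|\xi|\le2\Lambda\}$. Let $\tilde f\gtrsim|f|+\Lambda^{-1}|\nabla f|$ be the majorant from Lemma \ref{lem:band}(2). Its spectrum lies in $B(0,\lambda)$.

\subsubsection{Freezing the jet}
Take a smooth dyadic partition of unity $\sum_{A\in2^\Z}\varphi(\cdot/A)=1$ on $(0,\infty)$, and a smooth partition of unity $\sum_{z\in\Z^\nu}\zeta(\cdot-z)=1$ on $\mathcal P\cong\R^\nu$, with $\varphi$ and $\zeta$ of compact support. Given dyadic numbers $A_0,\dots,A_n$, put $\theta_i^*:=(\sigma A_i)^{-2}$. Let $T$ be the positive diagonal map on $\mathcal P$ with $|TJ|^2=Q_{\theta^*}(J)$. Then
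\begin{equation}\label{eq:T}
|J|_{r_i}\le\sigma A_i|TJ|\qquad(J\in\mathcal P,\ 0\le i\le n).
\end{equation}
The functions
\[
b(J):=\zeta(TJ-z)\prod_{i=0}^n\varphi(|J|_{r_i}/A_i)
\]
form a partition of unity on $\mathcal P\setminus\{0\}$. We keep only those $b$ for which $b(J_{u,\xi})\ne0$ for some $u\in B(0,2)$ and $\Lambda/2\le|\xi|\le2\Lambda$. On $\supp b$ we have $|TJ|\lesssim\sigma^{-1}$. Hence, by \eqref{eq:lower}, we keep $O(K^C(\log\lambda)^{n+1})$ functions, and each satisfies
\begin{equation}\label{eq:Alower}
A_i\gtrsim h\Lambda r_i^m\quad(0\le i\le n),\qquad A_n\lesssim1 .
\end{equation}

Fix one such $b$. Let $B_u$ be the Fourier multiplier operator with symbol $b(J_{u,\xi})\exp(-Q_\theta(J_{u,\xi}))$. Define $L_u:\R^\nu\to\R^d$ by $\xi\cdot L_uy=y\cdot TJ_{u,\xi}$. By \eqref{eq:T}, the function $b\circ T^{-1}$ has bounded derivatives, and it is supported in a ball of radius $O(1)$. Applying Fourier inversion to it, we find that $B_u$ is convolution with a measure of mass $O(1)$, and that
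\begin{equation}\label{eq:major}
|B_uf(x)|+\Lambda^{-1}|B_u\nabla f(x)|\lesssim F_u(x):=\int_{\R^\nu}\frac{(H_u^\theta\tilde f)(x+L_uy)}{(1+|y|)^{\nu+1}}\,dy .
\end{equation}
Put
\[
U(x,t):=\int F_u(x-t\Gamma(u))\chi(u)\,du .
\]
This majorant has two properties. The first is immediate:
\begin{equation}\label{eq:slow}
F_u(x+L_uy)\le(1+|y|)^{\nu+1}F_u(x).
\end{equation}
For the second, note that $(1+|y|)^{-\nu-1}\lesssim\sum_{l\ge0}2^{-l}2^{-l\nu}\exp(-|y|^2/4^{l+1})$. Therefore $F_u\lesssim\sum_l2^{-l}H_u^{\theta+4^l\theta^*}\tilde f$, and
\begin{equation}\label{eq:Unorm}
\Big\|\sup_{1\le t\le2}U(\cdot,t)\Big\|_p\lesssim\mathfrak M\|f\|_p .
\end{equation}

\subsubsection{The iteration}

\begin{prop}[Weighted radial principle]\label{prop:radial}
Let $(f',\chi')$ be either $(f,\chi)$ or $(\Lambda^{-1}\partial_lf,\Gamma_l\chi)$ for some $1\le l\le d$, and let
\[
g(x,t):=\int(B_uf')(x-t\Gamma(u))\chi'(u)\,du .
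\]
Then
\[
\int_1^2\!\!\int_{\R^d}|g|^qU^{2-p}\,dx\,dt\lesssim\lambda^\eps K^C(h\Lambda)^{-1-\beta}\|f\|_p^p .
\]
\end{prop}

\begin{proof}
Fix $J^0\in\supp b$. By \eqref{eq:T}, every $J\in\supp b$ satisfies
\begin{equation}\label{eq:frozen}
|J|_{r_i}\sim A_i,\qquad|J-J^0|_{r_i}\lesssim\sigma A_i\qquad(0\le i\le n).
\end{equation}
By Lemma \ref{lem:poly}(3) there is a unit vector $e\in\R^k$ such that the numbers $a_j:=J^0_j(e)$ satisfy $|a_j|\sim|J^0_j|$ for all $j$. Let $j(i)$ be the largest index maximising $|a_j|r_i^j$. Then $j(i)$ is nonincreasing in $i$, and
\begin{equation}\label{eq:profile}
A_i\sim|a_{j(i)}|r_i^{j(i)},\qquad A_{i+1}\gtrsim K^{-j(i)}A_i .
\end{equation}
Let $i_*$ be the first index with $A_{i_*}\le\sigma^{-2}$. It exists by \eqref{eq:Alower}.

\medskip\noindent\fbox{The nonstationary case}\smallskip

Suppose that $j(i)=1$ for some $i<i_*$. Where $J=J_{u,\xi}\in\supp b$, \eqref{eq:frozen} gives
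\[
|\partial_e(\xi\cdot\Gamma)|\sim|J_1|\sim A_i/r_i,\qquad|J_j|\lesssim A_ir_i^{-j}.
\]
Differentiating in $u$, we have $|\partial_e^lJ_{u,\xi}|_r\lesssim\sum_{j\ge1}|J_{j+l}|r^j$. For $r\ge r_i$ this is $O(r^{-l}|J|_r)$. For $r\le r_i$ it is $O(r_i^{-l}|J_1|r)$. In both cases
\[
|\partial_e^lJ_{u,\xi}|_r\lesssim r_i^{-l}|J_{u,\xi}|_r .
\]
The same inequality then holds for the seminorms $Q_\theta^{1/2}$ and $|T\cdot|$. It follows that the $l$-th derivative along $e$ of the symbol of $B_u$ is $O((\sigma r_i)^{-l})$, uniformly in $\theta$.

For $t\in[1,2]$, the multiplier of $f'\mapsto g(\cdot,t)$ is an integral in $u$ with phase $t\xi\cdot\Gamma(u)$. Each integration by parts along $e$ gains $(\sigma A_i)^{-1}\le\sigma$, so the multiplier decays faster than any power of $\lambda$. Interpolating with the $O(1)$ bound on $L^\infty$ gives $\|g(\cdot,t)\|_p\lesssim\lambda^{-2}\|f\|_p$. This suffices, since $|g|\lesssim U$.

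From now on we assume that $j(i)\ge2$ for all $i<i_*$.

\medskip\noindent\fbox{Reduction to lines}\smallskip

Write $u=u'+se$ with $u'\perp e$. Let $\vartheta$ be a Schwartz function on $\R$ with spectrum in $[-1,1]$ and $|\vartheta|\ge1$ on $[1,2]$. For fixed $u'$ and an interval $I\subseteq[-2,2]$, define on $\R^{d+1}$
\[
G_I:=\vartheta(t)\int_I(B_uf')(x-t\Gamma(u))\chi'(u)\,ds,\qquad U_I:=\int_IF_u(x-t\Gamma(u))\chi(u)\,ds .
\]
By \eqref{eq:major}, $|G_I|\lesssim U_I$. Let $\mathcal I_i$ be the partition of $[-2,2]$ into intervals of length $r_i$, and put $\E_i:=\sum_{I\in\mathcal I_i}\E(G_I,U_I)$. Since $p-2\le q-1$, H\"older's inequality on a space of bounded measure gives
\[
\Big(\int|G|\Big)^q\lesssim\Big(\int U\Big)^{p-2}\int|G|^qU^{2-p}.
\]
Applying this to the integration in $u'$, we see that it suffices to bound $\E_0$ uniformly in $u'$.

\medskip\noindent\fbox{From one scale to the next}\smallskip

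We always have the trivial bound $\E_i\le K^q\E_{i+1}$. Call $i$ \emph{regular} if $N\le i\le i_*-N$ and $j(i-N)=j(i+N)$. At most $2N^2$ indices $i<i_*$ are not regular.

Let $i$ be regular and $j=j(i)$. As $j$ is a maximising index at both scales $r_{i\pm N}$,
\begin{equation}\label{eq:mono}
|a_l|r_i^l\le K^{-N}|a_j|r_i^j\qquad(l\ne j).
\end{equation}
Fix $I=[s_0,s_0+r_i]\in\mathcal I_i$. To a frequency $(\xi,\tau)\in\R^{d+1}$ we attach the polynomial
\[
R_{\xi,\tau}(v):=\frac{\tau+\xi\cdot\Gamma(u'+(s_0+r_iv)e)}{a_jr_i^j}.
\]
Let $\pi$ be the linear map from univariate polynomials to $\R^j$ which lists the coefficients of $v^{j-1},\dots,v^0$, normalised so that $\pi((v-v_0)^j)=\gamma_j(v_0)$. Put $\Pi(\xi,\tau):=\pi(R_{\xi,\tau})$. For $u=u'+(s_0+r_iv_0)e$ with $v_0\in[0,1]$, we have
\begin{equation}\label{eq:R}
a_jr_i^j\,R_{\xi,\tau}(v)=\big(\tau+\xi\cdot\Gamma(u)\big)+J_{u,\xi}(r_i(v-v_0)e).
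\end{equation}
We check the hypotheses of Lemma \ref{lem:step} for the $K$ intervals $I'\in\mathcal I_{i+1}$ contained in $I$.

If $(\xi,\tau)$ lies in the spectrum of $G_{I'}$, then $|\tau+\xi\cdot\Gamma(u)|\le1$ and $J_{u,\xi}\in\supp b$ for some $s\in I'$. By \eqref{eq:R}, \eqref{eq:frozen}, \eqref{eq:mono} and $A_i>\sigma^{-2}$, the polynomial $R_{\xi,\tau}(v)-(v-v_0)^j$ has coefficients $O(K^{-N})$. Thus $\Pi(\xi,\tau)=\gamma_j(v_0)+O(K^{-j})$, which is the spectral hypothesis.

Next let $y\in\R^j$ and $s\in I$. Translating $(x,t)$ by $\Pi^Ty$ translates $x-t\Gamma(u)$ by the vector $Y$ with
\[
\xi\cdot Y=y\cdot\Pi(\xi,-\xi\cdot\Gamma(u)).
\]
By \eqref{eq:R}, the right-hand side is a linear functional on $\mathcal P$ evaluated at $J_{u,\xi}$. By \eqref{eq:T}, this functional is bounded by $O(|y||J|_{r_i}/A_i)=O(\sigma|y||TJ|)$. Hence $Y=L_uy'$ with $|y'|\lesssim\sigma|y|\le K^{-j}|y|$. Now \eqref{eq:slow} gives \eqref{eq:temperate} for $U_{I'}$.

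So Lemma \ref{lem:step} applies. Since $(p-1-j(j+1)/2)_+\le p-\min\{m,j\}-m\beta$, we obtain
\begin{equation}\label{eq:onestep}
\E_i\lesssim K^{\eps+p-\min\{m,j(i)\}-m\beta}\,\E_{i+1}\qquad\text{for regular }i .
\end{equation}

\medskip\noindent\fbox{The last scale}\smallskip

We claim that
\begin{equation}\label{eq:last}
\E_{i_*}\lesssim\sum_{I\in\mathcal I_{i_*}}\|G_I\|_p^p\lesssim Kr_{i_*}^p\|f\|_p^p .
\end{equation}
The first inequality follows from $|G_I|\lesssim U_I$. For fixed $t$, the operator $f'\mapsto G_I(\cdot,t)$ is convolution with a measure of mass $O(r_{i_*}|\vartheta(t)|)$. By interpolation between $L^2$ and $L^\infty$, it is enough to show that each $\xi$ lies in the support of $O(K)$ of the corresponding multipliers.

This is trivial if $i_*=0$. Otherwise let $i=i_*-1$, $j=j(i)\ge2$ and $F(s)=\xi\cdot\Gamma(u'+se)$. Where $J_{u,\xi}\in\supp b$, \eqref{eq:frozen} gives $|F'(s)|\lesssim A_i/r_i$ and $|F^{(j)}(s)|\gtrsim A_i/r_i^j$. By Lemma \ref{lem:poly}(4), such $s$ lie in $O(1)$ intervals of length $O(r_i)$. These meet $O(K)$ members of $\mathcal I_{i_*}$, as required.

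\medskip\noindent\fbox{The total cost}\smallskip

Combining \eqref{eq:onestep}, \eqref{eq:last} and the trivial bound at the irregular indices, we get
\[
\E_0\lesssim\lambda^\eps K^C\,r_{i_*}^{m\beta}\prod_{i<i_*}K^{-\min\{m,j(i)\}}\ \|f\|_p^p .
\]
Let $i_0$ be the first index with $j(i_0)\le m$ or $i_0=i_*$. By \eqref{eq:profile} and \eqref{eq:Alower},
\[
\prod_{i<i_*}K^{-\min\{m,j(i)\}}=r_{i_0}^m\prod_{i_0\le i<i_*}K^{-j(i)}\lesssim r_{i_0}^m\frac{A_{i_*}}{A_{i_0}}\lesssim\frac{\sigma^{-2}}{h\Lambda}.
\]
Also $r_{i_*}^m\lesssim\sigma^{-2}/(h\Lambda)$ by \eqref{eq:Alower}. The proposition follows.
\end{proof}

\subsubsection{Absorbing the weight}
Let $g$ be as in Proposition \ref{prop:radial} with $(f',\chi')=(f,\chi)$. Let $g^*$ and $U^*$ be the suprema of $|g|$ and $U$ over $t\in[1,2]$. We have
\[
(g^*)^q\lesssim\Lambda\int_1^2\big(|g|^q+|\Lambda^{-1}\partial_tg|^q\big)\,dt,
\]
and $-\Lambda^{-1}\partial_tg$ is a sum of $d$ functions covered by the proposition. Therefore
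\[
\int(g^*)^q(U^*)^{2-p}\,dx\lesssim\lambda^\eps K^Ch^{-1}(h\Lambda)^{-\beta}\|f\|_p^p .
\]
Since $q-p=p-2$, H\"older's inequality gives
\[
\|g^*\|_p\le\Big(\int(g^*)^q(U^*)^{2-p}\Big)^{1/q}\|U^*\|_p^{1-p/q}.
\]
We insert \eqref{eq:Unorm}, sum over the functions $b$, and choose $n$ so large that all factors $K^C$ together are $O(\lambda^\eps)$. This yields, uniformly in $\theta$,
\begin{equation}\label{eq:annulus}
\|M^\theta f\|_p\lesssim\lambda^{3\eps}\big(h^{-1}(h\Lambda)^{-\beta}\big)^{1/q}\,\mathfrak M^{1-p/q}\|f\|_p .
\end{equation}

A general function with spectrum in $B(0,\lambda)$ is a sum of dyadic pieces as above and one piece with spectrum in $B(0,2/h)$. We estimate the latter by Lemma \ref{lem:band}(1), and obtain
\[
\mathfrak M\lesssim h^{-1/p}+\lambda^{3\eps}h^{-1/q}\,\mathfrak M^{1-p/q}.
\]
As $\mathfrak M$ is finite and $q<2p$, this gives $\mathfrak M\lesssim\lambda^{6\eps}h^{-1/p}$. Since $\eps$ is arbitrary, \eqref{eq:thick1} follows. Inserting this bound into \eqref{eq:annulus} with $\theta=0$ gives \eqref{eq:thick2} with $\beta_0=\beta/q$. \qed

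\section{The thinness theorem}\label{sec:thin}

At a generic point, the vanishing orders of a finite dimensional space of analytic functions have no gaps. We prove a quantitative form of this classical fact, in terms of singular values, and use it to bound the volume of the manifold.

\subsection{Statement of theorem}

\begin{thm}\label{thm:thin}
Let $\Gamma:\R^k\to\R^d$ be a polynomial map of degree at most $N$ with coefficients $O(1)$. Let $m\ge p_*(\rho,d-k)$ and $0<w\le1$. Suppose that
\begin{equation}\label{eq:thinhyp}
\sup_{[0,1]^k}\det(D\Gamma^TD\Gamma)^{1/2}\gtrsim w,\qquad\osc_{[0,1]^k}\xi\cdot\Gamma\gtrsim w^{1/\rho}|\xi|\quad(\xi\in\R^d).
\end{equation}
Then for every $0<r\le1/2$ there is a nonnegative polynomial $P$ of degree at most $2Nd$, with $\sup_{[0,1]^k}P=1$, such that
\[
\osc_{B(u,r)}\xi\cdot\Gamma\gtrsim P(u)^{1/2}(wr)^m|\xi|\qquad(u\in[0,1]^k,\ \xi\in\R^d).
\]
The implicit constant depends only on $N,d,m,\rho$ and the constants in the hypotheses.
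\end{thm}

\subsection{Proof of Theorem \ref{thm:thin}}

\subsubsection{Singular values}
Put $\|\xi\|:=|J_{0,\xi}|_1$. By \eqref{eq:thinhyp} this is a Euclidean norm on $\R^d$, and
\begin{equation}\label{eq:norms}
w^{1/\rho}|\xi|\lesssim\|\xi\|\lesssim|\xi| .
\end{equation}
Let $0<s_1(u)\le\dots\le s_d(u)$ be the singular values of the injective map
\[
(\R^d,\|\cdot\|)\to(\mathcal P,|\cdot|_r),\qquad\xi\mapsto J_{u,\xi}.
\]
By \eqref{eq:jetosc}, $s_d(u)\lesssim r$ on $[0,1]^k$. Let $P_l(u)$ be the elementary symmetric function of degree $d-l+1$ in $s_1(u)^2,\dots,s_d(u)^2$, with $P_{d+1}=1$. Up to sign, it is a coefficient of the characteristic polynomial of the Gram matrix. It is therefore a polynomial in $u$ of degree at most $2Nd$, and $P_l\sim(s_l\cdots s_d)^2$. Define
\[
\bar P_l:=\sup_{[0,1]^k}P_l,\qquad\bar s_l:=(\bar P_l/\bar P_{l+1})^{1/2},\qquad P:=P_1/\bar P_1 .
\]
On $[0,1]^k$ we have
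\begin{equation}\label{eq:s1}
s_1(u)^2\sim P_1(u)/P_2(u)\ge P(u)\,\bar s_1^2 .
\end{equation}
By Lemma \ref{lem:poly}(3) there is a ball $B_0\subseteq[0,1]^k$ of radius $\gtrsim1$ on which $P_l\sim\bar P_l$ for all $l$. On this ball $s_l\sim\bar s_l$ for all $l$.

\subsubsection{There are no gaps}

\begin{lem}\label{lem:gap}
We have $\bar s_d\sim r$, and $\bar s_{l+1}\lesssim\bar s_l/r$ for $1\le l<d$.
\end{lem}

\begin{proof}
For every $\xi$, equivalence of norms gives
\begin{equation}\label{eq:grad}
\sup_{u\in B_0}|J_{u,\xi}|_r\ge r\sup_{B_0}|\nabla(\xi\cdot\Gamma)|\gtrsim r\|\xi\| .
\end{equation}
This proves the first claim.

Fix $l<d$ and put $g:=\bar s_l/\bar s_{l+1}$. For $u\in B_0$, let $V_u\subseteq\R^d$ be the span of the first $l$ vectors of an orthonormal basis of singular vectors at $u$. Distances in $\R^d$ are measured by $\|\cdot\|$. If $u,u'\in B_0$, $|u-u'|\le r$ and $\xi\in V_u$, then \eqref{eq:jetosc} gives
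\[
\dist(\xi,V_{u'})\le\frac{|J_{u',\xi}|_r}{s_{l+1}(u')}\lesssim\frac{|J_{u,\xi}|_r}{\bar s_{l+1}}\lesssim g\|\xi\| .
\]
Let $\xi$ be a unit vector in the space attached to the centre of $B_0$. Any $u\in B_0$ can be reached from the centre in $O(1/r)$ steps of length at most $r$. Projecting orthogonally at each step, we find that $\dist(\xi,V_u)\lesssim g/r$. Since $s_d(u)\lesssim r$ and $\bar s_l\lesssim gr$, it follows that
\[
|J_{u,\xi}|_r\lesssim\bar s_l+r\cdot g/r\lesssim g\qquad(u\in B_0).
\]
Comparison with \eqref{eq:grad} gives $g\gtrsim r$.
\end{proof}

\subsubsection{The volume bound}
The map $D\Gamma(u)^T:\xi\mapsto\nabla(\xi\cdot\Gamma)(u)$ factors as
\[
(\R^d,|\cdot|)\longrightarrow(\R^d,\|\cdot\|)\longrightarrow(\mathcal P,|\cdot|_r)\longrightarrow\R^k .
\]
The first arrow has norm $O(1)$ and the last has norm $1/r$. Taking $k$-th exterior powers, we get $\det(D\Gamma^TD\Gamma)^{1/2}\lesssim r^{-k}s_{c+1}\cdots s_d$. Lemma \ref{lem:gap} gives $\bar s_l\lesssim\min\{r,\bar s_1r^{1-l}\}$. By \eqref{eq:thinhyp},
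\begin{equation}\label{eq:volume}
w\lesssim r^{-k}\bar P_{c+1}^{1/2}=\prod_{l=c+1}^d\frac{\bar s_l}r\lesssim\prod_{l=c+1}^d\min\{1,\bar s_1r^{-l}\}.
\end{equation}

Let $D$ be the point of $[c+1,d]$ nearest to $\log\bar s_1/\log r$, and put $\Theta(D):=\sum_{l>c}(D-l)_+$. Lemma \ref{lem:gap} gives $\bar s_1\gtrsim r^d$, so in all cases $\bar s_1\gtrsim r^D$. We also have
\[
w\lesssim r^{\Theta(D)}.
\]
Indeed, this is trivial if $D=c+1$. Otherwise $\bar s_1\le r^D$, and it follows from \eqref{eq:volume}.

For an integer $D\ge c+1$ we have $\Theta(D)=\binom{D-c}2$, and the assumption $m\ge p_*$ gives
\[
(m-1/\rho)\,\Theta(D)\ge D-m .
\]
Both sides are affine between consecutive integers, so this holds for all real $D\ge c+1$. Consequently
\[
w^{m-1/\rho}r^m\lesssim r^{(m-1/\rho)\Theta(D)+m}\le r^D\lesssim\bar s_1 .
\]
Together with \eqref{eq:norms} and \eqref{eq:s1}, this gives
\[
|J_{u,\xi}|_r\ge s_1(u)\|\xi\|\gtrsim P(u)^{1/2}(wr)^m|\xi| .
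\]
The theorem follows from \eqref{eq:jetosc}. \qed

\section{Locating the degenerate part}\label{sec:proof}

\subsection{Setup}
Condition \eqref{eq:slab} passes to smaller measures. After a partition of unity, a rotation and a normalisation, we may therefore assume that $\mu$ is the image of $\psi(u)\,du$ under a smooth map $\Gamma(u)=(u_0+u,\gamma(u))$. Here $u_0\in\R^k$ is fixed, and $0\le\psi\le1$ is smooth and supported in $(0,1)^k$.

\subsection{Statement of theorem}

\begin{thm}\label{thm:decomp}
Assume \eqref{eq:slab}, and let $m\ge p_*$ be rational. For every small $\eps>0$ there is $N$ such that, for all large $\lambda$,
\[
\mu\lesssim\mu_0+\sum_{\iota}w_\iota\,(\Phi_\iota)_*\big(1_{B(0,1)}\,du\big),
\]
where:
\begin{enumerate}
\item $\mu_0$ is a positive measure of mass at most $\lambda^{-1/2}$, supported in a fixed ball;
\item the sum has at most $\lambda^{C\eps}$ terms, and $0<w_\iota\le1$;
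\item each $\Phi_\iota:B(0,1)\to\R^d$ lies within $\lambda^{-1}$ of a $(m,\lambda^{-C\eps}w_\iota^m,\lambda)$-thick polynomial map $\Gamma_\iota$, of degree at most $N$ and with coefficients $O(1)$.
\end{enumerate}
The exponent $C$ depends only on $k$ and $m$.
\end{thm}

\subsection{Proof of Theorem \ref{thm:decomp}}
Let $\eps\le1/(10d)$, and let $\eta\sim\lambda^{-\eps}$ be the reciprocal of an integer. Put $\kappa:=\eta^3$ and $N:=\lceil10m/\eps\rceil$. On a set of diameter $O(\eta)$, a function with bounded $C^{N+1}$ norm differs from its Taylor polynomial of degree $N$ by $O(\lambda^{-10m})$ in $C^1$. Every oscillation or Jacobian which we compare with such an error is $\gtrsim\lambda^{-5m}$, so these errors are negligible.

\subsubsection{Reduction to a semialgebraic set}
Tile $[0,1]^k$ by cubes of side $\eta$. On each cube, let $\tilde\Gamma$ and $\tilde\psi$ be Taylor polynomials of $\Gamma$ and $\psi$. For dyadic $a\in[\lambda^{-1},1]$, let $E$ be the part of the cube where $a\le\tilde\psi<2a$. There are $O(\eta^{-k}\log\lambda)$ such sets. We have $\psi\sim a$ on $E$, and $\psi\lesssim\lambda^{-1}$ outside their union. It thus suffices to decompose one measure $a\,\Gamma_*(1_E\,du)$, with a remainder of mass $O(\lambda^{-1})$.

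\subsubsection{Good and bad points}
Let $E'\subseteq E$ be a semialgebraic set of positive measure and bounded complexity. By Theorem \ref{thm:YG}, it is covered by $O(1)$ charts $\Psi:(0,1)^k\to E'$ with $C^{N+1}$ norm at most $1$. Fix a chart, and put
\[
\Phi:=\tilde\Gamma\circ\Psi,\qquad\omega:=a\,|\det D\Psi| .
\]
We say that $u$ is \emph{light} if $\omega(u)\le\lambda^{-1}$. A point $u$ that is not light is \emph{good} if $B(u,3\kappa)\subseteq(0,1)^k$ and
\begin{equation}\label{eq:good}
\osc_{B(u',r)}\xi\cdot\Phi\ge\eta^{km+1}\Big(r\sup_{B(u,\kappa)}\omega\Big)^m|\xi|
\end{equation}
for all $u'\in B(u,2\kappa)$, $\kappa/\lambda\le r\le\kappa$ and $\xi\in\R^d$. The remaining points are \emph{bad}. As $m$ is rational, the Tarski--Seidenberg theorem shows that the set $Z_\Psi$ of bad points is semialgebraic, of complexity bounded independently of $\lambda$.

\begin{lem}\label{lem:bad}
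For large $\lambda$ we have $|\Psi(Z_\Psi)|\lesssim\lambda^{-\eps_1}|E'|$, where $\eps_1:=\eps/(4Nd)$.
\end{lem}

The point is that $\eps_1$ does not depend on the complexity of $E'$, although the implicit constant does.

\begin{proof}
Tile $(0,1)^k$ by cubes $Q=u_Q+\eta(0,1)^k$, and put $\omega_Q:=\sup_Q\omega$. If $\omega_Q\le\lambda^{-1}$, then $Q$ has no bad points. Otherwise put $w:=\eta^k\omega_Q\in[\lambda^{-2},1]$. Let $\Gamma_Q$ be the Taylor polynomial of $v\mapsto\Phi(u_Q+\eta v)$ at the centre of the unit cube.

The Jacobian determinant of the first $k$ components of $\Gamma_Q$ is a polynomial whose absolute value is $\eta^k\omega/a$, up to a negligible error. This gives the first condition in \eqref{eq:thinhyp} for $\Gamma_Q$. By Lemma \ref{lem:poly}(1) and \eqref{eq:area}, it also gives
\begin{equation}\label{eq:mass}
w\sim\int_Q\omega\lesssim a|\Psi(Q)|\lesssim\mu\big(\Gamma(\Psi(Q))\big).
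\end{equation}
By \eqref{eq:slab}, any slab containing $\Gamma(\Psi(Q))$ has width $\gtrsim w^{1/\rho}$. This is the second condition in \eqref{eq:thinhyp}.

Apply Theorem \ref{thm:thin} to $\Gamma_Q$ at each dyadic scale in $[\lambda^{-2},1/2]$. This produces $O(\log\lambda)$ polynomials $P$. Discard the points of the unit cube where one of them is less than $\eta$, and the points within $\eta$ of the boundary. By Lemma \ref{lem:poly}(2), the discarded set has measure $O(\lambda^{-\eps_1})$.

Let $v$ be a remaining point and $u=u_Q+\eta v$. Then $B(u,3\kappa)\subseteq Q$, and every $P$ is at least $\eta/2$ on $B(v,3\eta^2)$. For $u'$ and $r$ as in \eqref{eq:good}, Theorem \ref{thm:thin} therefore gives
\[
\osc_{B(u',r)}\xi\cdot\Phi\gtrsim\eta^{1/2}(\eta^{k-1}\omega_Qr)^m|\xi| .
\]
This implies \eqref{eq:good} for large $\lambda$, so $u$ is not bad.

By \eqref{eq:mass} we conclude that $\int_{Z_\Psi\cap Q}\omega\lesssim\lambda^{-\eps_1}\int_Q\omega$. Summing over $Q$ and using \eqref{eq:area} proves the lemma.
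\end{proof}

\subsubsection{Iteration}
Let $E_0:=E$. Given $E_i$, let $E_{i+1}$ be the union of the sets $\Psi(Z_\Psi)$ over the charts of $E_i$. We stop if $E_i$ has measure zero. The complexity of $E_i$ is bounded independently of $\lambda$, so Lemma \ref{lem:bad} gives $|E_i|\lesssim_i\lambda^{-i\eps_1}$. After $\lceil1/\eps_1\rceil$ steps, the remaining set has measure $O(\lambda^{-1})$. We put it into $\mu_0$, together with the images of the light points of the $O(1)$ charts used.

In each chart, cover the good points by $O(\kappa^{-k})$ balls $B(u,\kappa)$ with good centres. For each such ball put
\[
\Phi_\iota(v):=\Gamma(\Psi(u+\kappa v)),\qquad w_\iota:=\kappa^k\sup_{B(u,\kappa)}\omega,
\]
and let $\Gamma_\iota$ be the Taylor polynomial at $0$ of $v\mapsto\Phi(u+\kappa v)$. By \eqref{eq:good}, $\Gamma_\iota$ is $(m,\frac12\eta^{km+1}w_\iota^m,\lambda)$-thick. The domination of $\mu$ follows from the first inequality in \eqref{eq:area}. \qed

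\subsection{Proof of Theorem \ref{thm:general}}
Let $p_*<p<\infty$, and let $M$ be defined like $\M$ but with $1\le t\le2$. It suffices to find $\eps_0>0$ such that
\begin{equation}\label{eq:goal}
\|Mf\|_p\lesssim\lambda^{-\eps_0}\|f\|_p
\end{equation}
whenever $f$ has spectrum in $\{\lambda/4\le|\xi|\le\lambda\}$. Indeed, for $t\sim2^j$ the frequencies below $2^{-j}$ are controlled by the Hardy--Littlewood maximal function. For the frequencies of size $2^{l-j}$, we replace the supremum in $j$ by an $\ell^p$ sum and rescale \eqref{eq:goal}. The Littlewood--Paley pieces satisfy $\sum_j\|f_j\|_p^p\lesssim\|f\|_p^p$, so the resulting bound $O(2^{-l\eps_0})$ can be summed in $l$.

Choose exponents $p_*<m<p_1<p<p_2$, with $m$ rational and $p_2>m_2:=\max\{2,k/\rho\}$.

\medskip\noindent\fbox{No loss at $p_1$}\smallskip

Let $f$ have spectrum in $B(0,\lambda)$, and let $\tilde f$ be its majorant from Lemma \ref{lem:band}(2). Apply Theorem \ref{thm:decomp}. By Lemma \ref{lem:band}(1), the contribution of $\mu_0$ is $O(\|f\|_{p_1})$. Taking $\chi\ge1_{B(0,1)}$, each remaining term is bounded pointwise by $O(w_\iota M_{\Gamma_\iota}\tilde f)$. By \eqref{eq:thick1}, this has norm $\lesssim\lambda^{C'\eps}w_\iota^{1-m/p_1}\|f\|_{p_1}$, with $C'$ independent of $\eps$. Summing over $\iota$, we get
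\begin{equation}\label{eq:noloss}
\|M(|f|)\|_{p_1}\lesssim_{\eps'}\lambda^{\eps'}\|f\|_{p_1}\qquad\text{for every }\eps'>0 .
\end{equation}

\medskip\noindent\fbox{A gain at $p_2$}\smallskip

Let $f$ have spectrum in $\{\lambda/4\le|\xi|\le\lambda\}$, and put $\delta=\lambda^{-\eps}$. Use a nonnegative smooth partition of unity to split $\psi$ into $O(\delta^{-k})$ pieces, each supported in a ball $B(u,2c_0\delta)$. Here $c_0>0$ is a small constant depending on $\psi$.

The pieces with $\psi(u)<\delta$ add up to a function bounded by $\min\{\psi,2\delta\}$. Their maximal operator satisfies \eqref{eq:noloss}, and has norm $O(\delta)$ on $L^\infty$. By interpolation it gains a power of $\lambda$ on $L^{p_2}$.

For any other piece we have $\psi\ge\delta/2$ on $B(u,3c_0\delta)$. A ball of radius $c_0\delta r$ in this set has mass $\gtrsim\delta^{k+1}r^k$. By \eqref{eq:slab}, the Taylor polynomial of $v\mapsto\Gamma(u+c_0\delta v)$ of sufficiently high degree is $(m_2,h,\lambda)$-thick, with $h\sim\delta^{(k+1)/\rho}$. Replacing the map by this polynomial changes the maximal function by $O(\lambda^{-1}\|f\|_{p_2})$ in norm, by Lemma \ref{lem:band}(1) applied to $\nabla f$. Now \eqref{eq:thick2} bounds the sum of these pieces by $O(\lambda^{C'\eps-\beta_0})$. Neither $C'$ nor $\beta_0$ depends on $\eps$, so this is a gain when $\eps$ is small.

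Thus \eqref{eq:goal} holds at $p_2$. Interpolation with \eqref{eq:noloss} gives it at $p$. \qed

\begin{proof}[Proof of Corollary \ref{cor:type}]
Split $\psi$ as in the last step. By hypothesis, every rescaled Taylor polynomial is $(m,h,\lambda)$-thick with $h\sim\delta^m$. So \eqref{eq:thick2} gives \eqref{eq:goal} for every $p>m$.
\end{proof}

\noindent{\it Remark.} The gap between Theorem \ref{thm:main} and Conjecture \ref{conj} arises in the reduction to lines. That step sees only the radius of the largest ball on which the phase is essentially constant, whereas \eqref{eq:slab} controls the measure of the whole sublevel set.

\section{Appendix}\label{sec:app}

\subsection{Facts about polynomials}

\begin{lem}\label{lem:poly}
The following hold for real polynomials of degree at most $N'$, with constants depending on $N'$ and $k$.
\begin{enumerate}
\item On $[0,1]^k$ we have $\sup|\nabla P|\lesssim\sup|P|\sim\int|P|$.
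\item The set of points of $[0,1]^k$ where $|P|<\tau\sup|P|$ has measure $O(\tau^{1/N'})$.
\item Given $O(1)$ polynomials, there is a ball of radius $\gtrsim1$ in $[0,1]^k$ on which each satisfies $|P|\sim\sup|P|$. If they are homogeneous, there is a unit vector $e$ such that each satisfies $|P(e)|\sim\sup|P|$.
\item If $F$ is univariate, $j\ge2$ and $A,r>0$, then the set where $|F'|\lesssim A/r$ and $|F^{(j)}|\gtrsim A/r^j$ is covered by $O(1)$ intervals of length $O(r)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is equivalence of norms. Part (2) is the Remez inequality \cite{BG73}. Part (3) follows from the first two. For (4), factorise $F'$ over $\mathbb C$. This gives $|F^{(j)}(s)|\lesssim|F'(s)|\dist(s,Z)^{1-j}$, where $Z$ is the set of roots of $F'$.
\end{proof}

\subsection{Facts about the Fourier transform}

\begin{lem}\label{lem:band}
Let $\Lambda\ge1$, and let $f\in L^p(\R^d)$ have spectrum in $B(0,2\Lambda)$.
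\begin{enumerate}
\item For $|y|\lesssim1$, we have $\big\|\sup_{1\le t\le2}|f(\cdot-ty)|\big\|_p\lesssim\Lambda^{1/p}\|f\|_p$.
\item There is $\tilde f\ge0$ with spectrum in $B(0,\Lambda)$ such that $\|\tilde f\|_p\lesssim\|f\|_p$ and $|f(x+z)|+\Lambda^{-1}|\nabla f(x+z)|\lesssim\tilde f(x)$ for $|z|\lesssim\Lambda^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), combine $\sup_{[1,2]}|F|^p\lesssim\Lambda\int_1^2(|F|^p+|F'/\Lambda|^p)$ with Bernstein's inequality. For (2), convolve $(1+|x|)^{-d-1}$ with a nonzero nonnegative Schwartz function with spectrum in the unit ball. The result $\phi$ is comparable to $(1+|x|)^{-d-1}$, and we may take $\tilde f=|f|*\Lambda^d\phi(\Lambda\cdot)$.
\end{proof}

\begin{lem}\label{lem:slab}
If $0<\rho<1$, then \eqref{eq:decay} implies \eqref{eq:slab}.
\end{lem}

\begin{proof}
Let $\phi\ge1_{[-1,1]}$ be a Schwartz function. The mass of the slab is at most
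\[
\int\phi\Big(\frac{\xi\cdot y-b}\delta\Big)\,d\mu(y)\lesssim\int|\widehat\phi(s)||\widehat\mu(s\xi/\delta)|\,ds\lesssim\delta^\rho.\qedhere
\]
\end{proof}

\subsection{Semialgebraic charts}
A semialgebraic set has \emph{bounded complexity} if it is defined by boundedly many polynomial conditions of bounded degree, with arbitrary real coefficients. The same term applies to a map through its graph.

\begin{thm}[Yomdin--Gromov \cite{Gro87,Bur08}]\label{thm:YG}
Let $E\subseteq[0,1]^k$ be semialgebraic of dimension $k$, and let $n\ge1$. Then $E$ is covered by the images of finitely many semialgebraic $C^n$ maps $\Psi:(0,1)^k\to E$, whose derivatives of order at most $n$ are bounded by $1$. The number and the complexity of these maps are bounded in terms of $k$, $n$ and the complexity of $E$.
\end{thm}

Almost every fibre of such a map is finite, and hence has $O(1)$ points. The area formula then gives, for every Borel set $A\subseteq(0,1)^k$,
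\begin{equation}\label{eq:area}
|\Psi(A)|\le\int_A|\det D\Psi|\lesssim|\Psi(A)| .
\end{equation}

\end{document}
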